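\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\gn}{{\mathfrak N}_{\rm gen}}
\newcommand{\gt}{{\mathfrak T}}
\newcommand{\kp}{{\mathcal P}_{\rm gen}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kn}{{\mathcal N}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Generalized Calabi--Yau structures and twistor spaces]
{Generalized Calabi--Yau structures, twistor spaces, and positive cycles}
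\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the period map for Hitchin's generalized Calabi--Yau structures \cite{Hitchin}. These are closed complex forms $\varphi$ of a special algebraic type. They include holomorphic volume forms and the forms $\exp(B+i\omega)$, with $\omega$ symplectic and $B$ real and closed. On a four-manifold the class of $\varphi$ spans a point, its period, in an open subset $\widetilde Q$ of the quadric defined by the Mukai pairing.

For the manifold underlying a K3 surface, Huybrechts \cite{Huy} showed that each point of $\widetilde Q$ is a period. He also found a symplectic form on the moduli space $\gn$ for which the symplectic structures form a Lagrangian submanifold. His moduli space parametrizes only structures of hyperk\"ahler type. We ask what happens in higher dimension, and what happens when that hypothesis is dropped.

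For the first question, let $M$ underlie an irreducible holomorphic symplectic manifold of complex dimension $2n$, and fix a connected component $\gt$ of its Teichm\"uller space. The period domain $\widetilde Q$ now lies in the projectivization of $\IC e\oplus H^2(M,\IC)\oplus\IC f$, and $\gn$ is the moduli space of structures of hyperk\"ahler type belonging to $\gt$. The case $n=1$ of the following is Huybrechts' theorem.

\begin{theorem}\label{thmA}
{\rm i)} For every $n$, the period map $\kp:\gn\to\widetilde Q$ is a surjective local homeomorphism. Its fibre over $re+\sigma+sf$ is one point if $r\ne0$. If $r=0$, it is the fibre over $\sigma$ of the classical period map of $\gt$.

{\rm ii)} The space $\gn$ has a natural symplectic form. On the open set $r\neq0$ the class of the $B$-field is a fibration with Lagrangian fibres. The fibre over zero is the moduli space of hyperk\"ahler symplectic forms belonging to $\gt$.
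\end{theorem}

This is obtained by combining the Torelli theory of hyperk\"ahler manifolds \cite{Basic,Verb,AV} with the rigidity theorem in \cite{AFSU}. The second question needs a new method, because there is no hyperk\"ahler metric to work with. We treat it for all closed four-manifolds at once. A maximal positive subspace $\Pi$ of the even cohomology determines a compact quadric $T_\Pi\subset\widetilde Q$, its \emph{twistor space}, and a maximal positive subspace $W_\Pi\subset H^2(M,\IR)$. For K3 surfaces the $T_\Pi$ are the quadrics $\IP^1\times\IP^1$ on which the proof in \cite{Huy} is based.

\begin{theorem}\label{thmB}
Let $M$ be a closed oriented four-manifold that carries a generalized Calabi--Yau structure. No K\"ahler condition is imposed.

{\rm i)} A twistor space $T_\Pi$ contains the period of a generalized Calabi--Yau structure if and only if $W_\Pi$ is not orthogonal to the class of any smoothly embedded sphere of self-intersection $-1$.

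{\rm ii)} Suppose that there is no such sphere, as is the case for K3. Then every generalized Calabi--Yau structure can be deformed to one with period in any prescribed $T_\Pi$. If two structures with periods in $T_\Pi$ are joined by a path of structures of symplectic type, then they are joined by such a path whose periods stay in $T_\Pi$.

{\rm iii)} If $M$ underlies a K3 surface, then every generalized Calabi--Yau structure can also be deformed to one with period in any prescribed orbit of ${\rm O}(H^*(M,\IZ))$.\end{theorem}

Twistor spaces cannot be replaced by points in this generality. For $b^+>1$, the period map is surjective only on K3 surfaces, tori and primary Kodaira surfaces (Corollary \ref{classif}).

The heart of the theorem is a statement about symplectic forms: on a minimal symplectic four-manifold, \emph{every maximal positive subspace of $H^2(M,\IR)$ contains the class of a symplectic form that is deformation equivalent to the given one}. For $b^+=1$ the twistor spaces are pairs of conjugate points, and i) and ii) are theorems of Li and Liu \cite{LL} and McDuff \cite{McD}. Their proofs use the many pseudoholomorphic curves provided by Seiberg--Witten theory. For $b^+>1$ these curves are not available, and to my knowledge the result is new.

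We use instead Sullivan's duality \cite{Sullivan} between taming forms and positive cycles. We show that a positive cycle of negative square contains a curve of negative square. The models for this step are Siu's decomposition \cite{Siu} and Demailly's regularization of currents \cite{Dem}. Almost complex versions of these are studied in \cite{Elk,TWZZ}, and the recent solution of the tamed-to-compatible problem \cite{OAI} includes a related description of the compatible cone by intersection positivity. We give a direct proof of what we need.

The statement one would like best is that \emph{every} generalized Calabi--Yau structure on a K3 surface is of hyperk\"ahler type. This is the conjecture that all symplectic forms on K3 are K\"ahler (see \cite{Don}), and I do not prove it. Nor do I show that every deformation class on K3 attains every symplectic period. Parts ii) and iii) are the forms of surjectivity that I can prove for an arbitrary deformation class.

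\medskip

Section \ref{GCY} fixes the notation and describes the twistor spaces. The period map of a hyperk\"ahler manifold is analysed in Section \ref{HK}. Section \ref{PC} contains the analysis of positive cycles, from which Theorem \ref{thmB} is deduced in Section \ref{Four}. The symplectic form on the moduli space is the topic of Section \ref{Lag}.

\section{Generalized Calabi--Yau structures and their twistor spaces}\label{GCY}

All manifolds are closed and connected. An element $X+\eta$ of $(T\oplus T^*)\otimes\IC$ acts on forms by $\iota_X+\eta\wedge$.

\begin{definition}
A \emph{generalized Calabi--Yau structure} on a manifold $M$ is a closed even complex form $\varphi$ whose annihilator $L_\varphi$ has rank $\dim M$ and satisfies $L_\varphi\cap\overline L_\varphi=0$ at every point.

Two such structures are \emph{isomorphic} if $\varphi'=c\exp(b)h^*\varphi$, with $c\in\IC^*$, an exact real two-form $b$, and a diffeomorphism $h$ isotopic to the identity.
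\end{definition}

The degree zero part $\varphi_0$ is constant. If it is not zero, then $\varphi=\varphi_0\exp(b+i\omega)$ with $b$ real and closed and $\omega$ symplectic \cite{Hitchin}. We then call $\varphi$ of \emph{symplectic type}.

In dimension four the conditions can be expressed through the Mukai pairing
$$\langle\varphi,\psi\rangle=\varphi_2\wedge\psi_2-\varphi_0\psi_4-\varphi_4\psi_0.$$
They say that $\langle\varphi,\varphi\rangle=0$ and that $\langle\varphi,\overline\varphi\rangle$ has no zeros. As in \cite{Huy}, we fix an orientation and require $\langle\varphi,\overline\varphi\rangle>0$. If $\varphi_0=0$, then $\varphi_2$ is a holomorphic two-form without zeros for a unique complex structure.

\begin{lemma}\label{tosympl}
In dimension four, every generalized Calabi--Yau structure can be deformed to one of symplectic type.
\end{lemma}

\begin{proof}
If $\varphi=\sigma+\varphi_4$, follow first the path $\sigma+(1-t)\varphi_4$ and then the path $t+\sigma$, for $0\le t\le1$. Both Mukai pairings are constant along these paths.
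\end{proof}

Let $H=H^2(M,\IR)$ be endowed with a non-degenerate symmetric form $q$. This will be the intersection form in dimension four and the Beauville--Bogomolov--Fujiki form on a hyperk\"ahler manifold. We write $q(x)=q(x,x)$. On $\widetilde H=\IR e\oplus H\oplus\IR f$ put
$$\langle re+x+sf,\,r'e+x'+s'f\rangle=q(x,x')-rs'-r's,$$
and let
$$\widetilde Q=\{v\mid \langle v,v\rangle=0,\ \langle v,\bar v\rangle>0\}\subset\IP(\widetilde H_\IC).$$
In dimension four $\widetilde H$ is the even cohomology, and the period of $\varphi$ is the line spanned by $[\varphi]$. A class $B\in H_\IC$ acts on $\widetilde H_\IC$ by the isometry
$$\exp(B)(re+x+sf)=re+(x+rB)+\bigl(s+q(B,x)+\tfrac r2q(B)\bigr)f.$$
The points of $\widetilde Q$ with $r\ne0$ are the $\exp(x)e$ with $q({\rm Im}\,x)>0$. Those with $r=0$ are the $\sigma+sf$ with $q(\sigma)=0$ and $q(\sigma,\bar\sigma)>0$.

\begin{definition}
The \emph{twistor space} of a maximal positive subspace $\Pi\subset\widetilde H$ is $T_\Pi=\widetilde Q\cap\IP(\Pi_\IC)$. We denote by $W_\Pi$ the projection of $\Pi\cap f^\perp$ to $H$.
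\end{definition}

\begin{lemma}\label{twistor}
The space $W=W_\Pi$ is maximal positive in $H$. There are unique $B\in H$ and $\lambda>0$, depending continuously on $\Pi$, such that
$$\Pi=\exp(B)\bigl(\IR(e-\tfrac\lambda2f)\oplus W\bigr).$$
The twistor space $T_\Pi$ consists of the points $\exp(B+x)e$ with $x\in W_\IC$, $q(x)=-\lambda$, and of the points $\exp(B)\sigma$ with $0\ne\sigma\in W_\IC$, $q(\sigma)=0$.
\end{lemma}

\begin{proof}
The positive index of $f^\perp=H\oplus\IR f$ is one less than that of $\widetilde H$. So $\Pi\cap f^\perp$ is a hyperplane in $\Pi$, and it projects isometrically onto a maximal positive subspace of $H$. Its orthogonal complement in $\Pi$ has a unique generator $u$ with $e$-coefficient one. We can write $u=\exp(B)(e-\frac\lambda2f)$ with $\lambda=\langle u,u\rangle$. Then $\exp(-B)$ maps $\Pi\cap f^\perp$ into $\{e-\frac\lambda2f,f\}^\perp=H$, hence onto $W$. The description of $T_\Pi$ follows from $\exp(x)e=e+x+\frac12q(x)f$.
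\end{proof}

\section{Surjectivity and Global Torelli for hyperk\"ahler manifolds}\label{HK}

In this section $M$ and $\gt$ are as in Theorem \ref{thmA}. Thus $\gt$ is a connected component of the space of complex structures of K\"ahler type on $M$, taken up to isotopy, and its members are irreducible holomorphic symplectic. The form $q$ has signature $(3,b_2-3)$. We shall use three known facts.

\smallskip

(a) The classical period map $I\mapsto[\sigma_I]$ from $\gt$ to
$$\{\sigma\mid q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}\subset\IP(H_\IC)$$
is a surjective local homeomorphism \cite{Beauville,Basic}.

(b) Every $\alpha\in H$ with $q(\alpha)>0$ is represented by a Ricci-flat K\"ahler form for some complex structure in $\gt$. Any two such forms in the class $\alpha$ differ by a diffeomorphism isotopic to the identity. This is due to Amerik and Verbitsky \cite[Thm.\ 1.1 and Sect.\ 5]{AV} and rests on \cite{Verb}.

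(c) The subring of $H^*(M,\IR)$ generated by $H$ admits an injective linear map $\Psi$ to ${\rm Sym}^n\widetilde H$ with $\Psi(1)=e^n/n!$, which turns multiplication by $\exp(B)$ into the isometry $\exp(B)$. See \cite[Prop.\ 3.5]{Taelman}.

\smallskip

By (c), $\Psi(\exp x)=(\exp(x)e)^n/n!$. If $q(\sigma)=0$, we put $x=t\sigma$ and compare coefficients of $t^n$ to get $\Psi(\sigma^n)=\sigma^n$. Hence $\Psi(\exp(B)\sigma^n)=(\exp(B)\sigma)^n$.

So suppose that $\varphi$ is a multiple of $\exp(b+i\omega)$ with $q(\omega)>0$, or of $\exp(b)\sigma_I^n$. Then there is a unique $v\in\widetilde Q$ with $\Psi[\varphi]\in\IC^*v^n$. This is the \emph{period} of $\varphi$. It depends continuously on $[\varphi]$, because the Veronese map is an embedding.

Recall from \cite{Gualtieri} that a pair $(\varphi,\varphi')$ is \emph{generalized K\"ahler} if there are a Riemannian metric $g$, a real two-form $b$, and $g$-orthogonal complex structures $I_+,I_-$ such that
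\begin{equation}\label{GK}
L_{\exp(-b)\varphi}=\{X+gX\mid X\in T^{0,1}_{I_+}\}\oplus\{X-gX\mid X\in T^{0,1}_{I_-}\},
\end{equation}
and such that the same holds for $\varphi'$ with $-I_-$ in place of $I_-$. The data $(g,b,I_\pm)$ depend continuously on the pair. They satisfy $db=\pm d^c_+\omega_+=\mp d^c_-\omega_-$.

\begin{definition}
A generalized K\"ahler pair is \emph{hyperk\"ahler} if the Mukai pairings of $\varphi$ with $\overline\varphi$ and of $\varphi'$ with $\overline\varphi'$ have constant ratio. It \emph{belongs to $\gt$} if $I_+$ does. In that case we say that $\varphi$ is of \emph{hyperk\"ahler type} and belongs to $\gt$.

We let $\gn$ be the set of isomorphism classes of such $\varphi$, with the quotient topology from the $C^\infty$ topology on the space of pairs.
\end{definition}

The family $S^2\times S^2$ in the next proposition was introduced in \cite{Huy} for K3 surfaces, and it was studied by Glover and Sawon \cite{GS} in general.

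\begin{proposition}\label{structure}
Up to scalars, the hyperk\"ahler pairs belonging to $\gt$ correspond to the following data: a hyperk\"ahler metric $g$ with twistor sphere $S^2$ in $\gt$, a closed real two-form $b$, and a point $(I_+,I_-)\in S^2\times S^2$.

If $I_+=I_-=I$, then $\varphi$ is a multiple of $\exp(b)\sigma_I^n$. Otherwise it is a multiple of $\exp(b+x)$, where $x$ is parallel and ${\rm Im}\,x$ is a positive multiple of one of the K\"ahler forms of $g$.

For fixed $(g,b)$, the period of $\varphi$ defines a homeomorphism $S^2\times S^2\to T_\Pi$. Here $\Pi$ corresponds under Lemma \ref{twistor} to
$$W=\IR[\omega_I]+\IR[\omega_J]+\IR[\omega_K],\qquad\lambda=q(\omega_I),\qquad B=[b].$$
\end{proposition}

\begin{proof}
By the rigidity theorem of \cite{AFSU}, constancy of the ratio implies that $(g,I_+)$ and $(g,I_-)$ are K\"ahler and Ricci-flat. In particular $db=0$. As $I_+$ lies in $\gt$, the holonomy of $g$ is ${\rm Sp}(n)$. So both parallel complex structures $I_\pm$ lie in the twistor sphere.

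Now let any $(g,b,I_\pm)$ as in the statement be given. If $I_+=I_-=I$, the right hand side of (\ref{GK}) is $T^{0,1}\oplus T^{*1,0}$, which is the annihilator of $\sigma_I^n$.

For the other case write $T\otimes\IC=\IC^2\otimes E$, with the complexified quaternions acting as ${\rm End}(\IC^2)$. Then $T_I^{0,1}=\ell_I\otimes E$, and $I\mapsto\ell_I$ identifies $S^2$ with $\IP^1$. If $I_+\ne I_-$, there is a unique endomorphism $A$ of $\IC^2$ which is $-1$ on $\ell_{I_+}$ and $+1$ on $\ell_{I_-}$. It has trace zero and square one. Therefore
$$A=a_1I+a_2J+a_3K,\qquad a_1^2+a_2^2+a_3^2=-1,$$
and each such $(a_1,a_2,a_3)\in\IC^3$ arises exactly once. Put
$$x=g(A\,\cdot\,,\cdot\,)=a_1\omega_I+a_2\omega_J+a_3\omega_K.$$
Then the right hand side of (\ref{GK}) is $\{X-\iota_Xx\}$, which is the annihilator of $\exp(x)$. Moreover $q(x)=-\lambda$, so ${\rm Im}\,x\neq0$.

A closed form with the same annihilator as $\sigma_I^n$ or $\exp(x)$ is a constant multiple of it. This gives the description of $\varphi$, and likewise of $\varphi'$. Conversely, these forms are parallel, so they yield a hyperk\"ahler pair for any choice of the data. By Lemma \ref{twistor} the period map $S^2\times S^2\to T_\Pi$ is bijective. It is continuous, hence a homeomorphism.
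\end{proof}

For $n=1$ these are exactly the structures called hyperk\"ahler in \cite{Huy}. There one divides by all diffeomorphisms acting trivially on cohomology, and our $\gn$ maps onto that moduli space.

\begin{proof}[Proof of Theorem \ref{thmA}, {\rm i)}]
We first compute the fibres. By Proposition \ref{structure}, a structure with period $\exp(B+i\alpha)e$ is a multiple of $\exp(b+i\omega)$. Here $[b]=B$, and $\omega$ is a Ricci-flat K\"ahler form in the class $\alpha$ for a complex structure in $\gt$. All such $b$ and $\omega$ occur. By (b) there is one such $\omega$ up to isotopy, and two choices of $b$ differ by an exact form. So the fibre is a point.

A structure with period $\sigma+sf$ is a multiple of $\exp(b)\sigma_I^n$, with $[\sigma_I]=\sigma$ and $q([b],\sigma)=s$. It determines $I$. By Yau's theorem each $I$ in $\gt$ with period $\sigma$ occurs. Two choices of $b$ differ by a form whose class is of type $(1,1)$, hence by the sum of an exact form and a closed $(1,1)$-form. The latter has product zero with $\sigma_I^n$. So the fibre is the fibre of the classical period map over $\sigma$. It is not empty, by (a).

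Next, $\kp$ is continuous, and we claim that it is locally injective. Let $U\subset\gt$ be an open set on which the classical period map is injective. The pairs with $\varphi_0=0$ and $I_+\notin U$ form a closed set. Its complement defines an open subset of $\gn$, on which $\kp$ is injective by the above. These subsets cover $\gn$.

It remains to see that $\kp$ is open. For this it is enough to find, through each hyperk\"ahler pair, a continuous local section of the map from pairs to $\widetilde Q$. Let the given pair have data $(g,b,I_\pm)$ and period $v_0\in T_{\Pi_0}$, with $\Pi_0$ as in Proposition \ref{structure}. For $v$ near $v_0$, let $\Pi(v)$ be spanned by ${\rm Re}\,v$, ${\rm Im}\,v$ and the plane $v_0^\perp\cap\Pi_0$. This is a positive four-space with $v\in T_{\Pi(v)}$. Lemma \ref{twistor} attaches to it a triple $(W,\lambda,B)$ depending continuously on $v$.

The local Torelli theorem, the openness of the K\"ahler condition and Yau's theorem give a continuous family of hyperk\"ahler metrics through $g$ that realizes $(W,\lambda)$. Choose also a continuous family of closed forms through $b$ in the classes $B$. Then Proposition \ref{structure} determines $(I_+,I_-)$ as a continuous function of $v$. This is the required section.
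\end{proof}

\section{Positive cycles on almost K\"ahler four-manifolds}\label{PC}

Let $(M,\omega)$ be a symplectic four-manifold, $J$ a smooth compatible almost complex structure, and $g$ the associated metric. We write $a\cdot a'$ for the intersection form. A \emph{curve} is a closed, connected, somewhere injective $J$-holomorphic curve.

Let $\IP(TM)$ be the bundle of complex lines in $TM$. We write its points as $(x,\xi)$, where $\xi=u\wedge Ju$ for a unit vector $u$. Two-vectors are identified with two-forms by means of $g$.

\begin{definition}
A \emph{positive cycle} is a finite positive Borel measure $V$ on $\IP(TM)$ such that the functional $V(\alpha)=\int\langle\alpha,\xi\rangle\,dV$ vanishes on exact two-forms. We denote its Poincar\'e dual class by $[V]\in H^2(M,\IR)$ and its push-forward to $M$ by $\mu$. The cone of all classes $[V]$ is called $\ke$.
\end{definition}

Every curve defines a positive cycle. The mass of $V$ is $[V]\cdot[\omega]$. So $\{y\in\ke\mid y\cdot[\omega]=1\}$ is compact, and $\ke$ is the closed convex cone over this set.

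\begin{lemma}[Sullivan]\label{sullivan}
If $a\cdot y>0$ for all $0\ne y\in\ke$, then the class $a$ contains a closed form taming $J$.
\end{lemma}

\begin{proof}
Regard two-forms as functions on $\IP(TM)$. Suppose that the affine space of closed forms in the class $a$ misses the open cone of positive continuous functions. The Hahn--Banach theorem gives a positive measure $V\ne0$ which is non-positive on this affine space. Then $V$ vanishes on exact forms, and $a\cdot[V]\le0$.
\end{proof}

For a vector field $X$ we have $\langle d\iota_X\omega,\xi\rangle={\rm div}_\xi X$, because $\nabla_X\omega$ vanishes on complex lines. So a positive cycle is a stationary varifold:
\begin{equation}\label{stat}
\int{\rm div}_\xi X\,dV=0.
\end{equation}
The monotonicity formula (\cite[Sect.\ 5.1]{Allard}, \cite[\S\S17, 40]{Simon}) therefore applies. It shows that
\begin{equation}\label{density}
\mu(B_\eps(x))\le C\eps^2,\qquad\text{and that}\qquad\nu(x)=\lim_{\eps\to0}\frac{\mu(B_\eps(x))}{\pi\eps^2}
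\end{equation}
exists for every $x$. It also shows that, for every $x$,
\begin{equation}\label{cone}
\lim_{\eps\to0}\ \eps^{-2}\int_{r<\eps}|(\nabla r)^\perp|^2\,dV(y,\eta)=0.
\end{equation}
Here $r=d(x,y)$, the gradient is taken in $y$, and $\perp$ denotes the component normal to the plane $\eta$. Constants $C$ may depend on $J$, $g$ and the cycles at hand.

For nearby points $x,y$ let $P$ be parallel transport from $y$ to $x$ along the shortest geodesic.

\begin{lemma}\label{inter}
Let $V$ and $V'$ be positive cycles, and let $\nu'$ be the density of $V'$. Then
\begin{equation}\label{I1}
[V]\cdot[V']\ge-C\int\nu'\,d\mu,
\end{equation}
and for small $\eps$
\begin{equation}\label{I2}
\iint_{r<\eps}|\xi-P\eta|^2\,dV(x,\xi)\,dV'(y,\eta)\le C\eps^4.
\end{equation}
\end{lemma}

\begin{proof}
The two-form $*\eta\,dV'$ with measure coefficients is closed and represents $[V']$. The heat flow turns it into a smooth closed form in the same class. Thus, if $k_t$ is the heat kernel on two-forms,
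$$[V]\cdot[V']=\iint\langle\xi,k_t(x,y)*\eta\rangle\,dV\,dV'\qquad\text{for all }t>0.$$
The asymptotic expansion \cite[Thm.\ 2.30]{BGV} gives, uniformly on $M\times M$,
$$k_t=h_t\,\bigl(P+O(t)\bigr)+O(t),\qquad h_t=(4\pi t)^{-2}e^{-r^2/4t}\,u(x,y).$$
The function $u\ge0$ is smooth, supported near the diagonal, and positive on it.

We have $\xi=\frac12\omega_x+\xi^-$, with $\xi^-$ anti-self-dual, $|\omega_x|^2=2$ and $|\xi^-|^2=\frac12$. The same holds for $\eta$. Since $P$ is an isometry commuting with $*$,
\begin{align*}
\langle\xi,*P\eta\rangle&=\tfrac14\langle\omega_x,P\omega_y\rangle-\langle\xi^-,P\eta^-\rangle\\
&=\tfrac12|\xi^--P\eta^-|^2-\tfrac18|\omega_x-P\omega_y|^2\\
&=\tfrac12|\xi-P\eta|^2-\tfrac14|\omega_x-P\omega_y|^2.
\end{align*}
The last term is $O(r^2)$. Also $(t+r^2)h_t\le Ct^{-1}e^{-r^2/8t}$. We obtain
\begin{equation}\label{heat}
\frac12\iint h_t\,|\xi-P\eta|^2\,dV\,dV'\le[V]\cdot[V']+C\int m_t\,d\mu+Ct,
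\end{equation}
where
$$m_t(x)=\int t^{-1}e^{-r^2/8t}\,d\mu'(y)=\int_0^\infty\frac{\mu'(B_{s\sqrt t}(x))}{t}\;\frac s4\,e^{-s^2/8}\,ds.$$
By (\ref{density}), the functions $m_t$ are uniformly bounded, and they converge pointwise to a constant multiple of $\nu'$. Letting $t\to0$ in (\ref{heat}) gives (\ref{I1}). For $t=\eps^2$ we have $h_t\ge C^{-1}\eps^{-4}$ on $\{r<\eps\}$, and this gives (\ref{I2}).
\end{proof}

The next lemma says that mass cannot pass between parts of a cycle that have different densities. It takes the place of the plurisubharmonic methods available in the integrable case.

\begin{lemma}\label{cut}
Let $V$ be a positive cycle with density $\nu$, and let $F\ge0$ be a bounded Borel function on $\IR$. Then $F(\nu)V$ is a positive cycle.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\ge0$ on $[0,\infty)$ that is constant near $0$, is supported in $[0,1)$, and satisfies $\int_{\IR^2}\chi(|z|)\,dz=1$. For small $\eps$ put
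$$\nu_\eps(x)=\eps^{-2}\int\chi(r/\eps)\,d\mu(y).$$
These functions are smooth. By (\ref{density}) they are uniformly bounded and converge pointwise to $\nu$. We claim that
\begin{equation}\label{claim}
\int\bigl|d\nu_\eps|_\xi\bigr|\,dV(x,\xi)\longrightarrow0.
\end{equation}

Fix $(x,\xi)$ and a unit vector $w$ in the plane $\xi$. Extend $w$ to the vector field $Y(y)=P^{-1}w$ near $x$, so that $|\nabla Y|\le Cr$. Put $\phi(y)=\chi(r/\eps)$. The derivative of $r$ with respect to $x$ in the direction $w$ is $-\langle\nabla r,Y\rangle$. Hence
$$d\nu_\eps(w)=-\eps^{-2}\int\langle\nabla\phi,Y\rangle\,dV(y,\eta).$$
Split the scalar product into its parts tangent and normal to $\eta$. By (\ref{stat}) for $X=\phi Y$, the tangential part contributes
$$\eps^{-2}\int\phi\,{\rm div}_\eta Y\,dV=O(\eps).$$
For the normal part we use $|(\nabla\phi)^\perp|\le C\eps^{-1}|(\nabla r)^\perp|$. Since $w\wedge\xi=0$, we also have
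$$|Y^\perp|=|w\wedge P\eta|=|w\wedge(P\eta-\xi)|\le|\xi-P\eta|.$$
Therefore
$$\bigl|d\nu_\eps|_\xi\bigr|\le C\eps+C\eps^{-3}\int_{r<\eps}|\xi-P\eta|\,|(\nabla r)^\perp|\,dV(y,\eta).$$
Now integrate over $(x,\xi)$, and apply the Cauchy--Schwarz inequality and (\ref{I2}). This gives
$$\int\bigl|d\nu_\eps|_\xi\bigr|\,dV\le C\eps+C\left(\int\Bigl(\eps^{-2}\int_{r<\eps}|(\nabla r)^\perp|^2\,dV(y,\eta)\Bigr)d\mu(x)\right)^{1/2}.$$
The inner bracket is bounded by (\ref{density}), and it tends to zero pointwise by (\ref{cone}). Dominated convergence proves (\ref{claim}).

Let $\beta$ be a one-form, and let $F$ be any $C^1$ function. Then
$$V\bigl(F(\nu_\eps)\,d\beta\bigr)=-V\bigl(F'(\nu_\eps)\,d\nu_\eps\wedge\beta\bigr),$$
and the right hand side tends to zero by (\ref{claim}). So $\int F(\nu)\langle d\beta,\xi\rangle\,dV=0$. Thus the signed measure $\langle d\beta,\xi\rangle V$ has push-forward zero under $\nu$. The same identity therefore holds for every bounded Borel function $F$.
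\end{proof}

We need two results from geometric measure theory. By Allard's theorem (\cite[Sect.\ 5.5]{Allard}, \cite[\S42]{Simon}), a stationary varifold whose density is positive almost everywhere is rectifiable, with multiplicity equal to its density. By the theorem of Rivi\`ere and Tian \cite{RT}, an integer rectifiable two-cycle in $(M,\omega,J)$ whose tangent planes are positively oriented complex lines is a finite sum of curves with positive integer coefficients.

Put
$$\kn=\{y\in\ke\mid y\cdot y'\ge0\text{ for all }y'\in\ke\}.$$
This is a closed convex cone.

\begin{proposition}\label{decomp}
Every $y\in\ke$ is a convergent sum $y=N+\sum_jc_j[E_j]$, where $N\in\kn$, $c_j\ge0$, and the $E_j$ are curves of negative self-intersection.
\end{proposition}

\begin{proof}
Let $y=[V]$. For $c>0$ put
$$R={\bf 1}_{\{\nu=0\}}V,\qquad S_c=\nu^{-1}{\bf 1}_{\{\nu\ge c\}}V.$$
These are positive cycles by Lemma \ref{cut}, and
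$$V=R+\int_0^\infty S_c\,dc.$$
By the Lebesgue differentiation theorem, $S_c$ has density one at almost every point with respect to its own measure. It is therefore rectifiable of multiplicity one, and hence a finite sum of distinct curves. These sums increase as $c$ decreases. So
\begin{equation}\label{siu}
V=R+\sum_jc_jC_j
\end{equation}
for countably many curves $C_j$ and constants $c_j>0$. The series converges in mass, hence in cohomology.

We show that $[R]\in\kn$. Let $V'$ be any positive cycle. The density theorem \cite[Thm.\ 3.2]{Simon} has two consequences. First, each set $\{\nu'\ge c\}$ has finite two-dimensional Hausdorff measure. Second, $\mu$ vanishes on any subset of $\{\nu=0\}$ of finite two-dimensional Hausdorff measure. So $\nu'=0$ almost everywhere for $R$, and (\ref{I1}) gives $[R]\cdot[V']\ge0$.

Next let $C$ be a curve with $[C]^2\ge0$. Decompose $V'=R'+\sum c_j'C_j'$ as in (\ref{siu}). We have just seen that $[C]\cdot[R']\ge0$. Positivity of intersections gives $[C]\cdot[C_j']\ge0$. Hence $[C]\in\kn$. It remains to collect $R$ and the curves of non-negative square in (\ref{siu}) into $N$.
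\end{proof}

\section{Periods of arbitrary generalized Calabi--Yau structures}\label{Four}

We call an oriented four-manifold \emph{minimal} if it contains no smoothly embedded sphere of self-intersection $-1$. This holds whenever the intersection form is even.

Recall which curves of negative square survive a generic perturbation (see \cite[Ch.\ 2]{Wendl}). Given a smooth path of symplectic forms $\omega_t$, there is a smooth path of compatible $J_t$ for which every curve has index at least $-1$. The index of a curve of genus $\gamma$ in the class $A$ is $2(\gamma-1+c_1(A))$. It is even, hence non-negative. The adjunction formula
$$A^2=2\gamma-2+c_1(A)+2\delta,$$
in which $\delta\ge0$ counts the singularities, then gives $A^2\ge\gamma-1+2\delta$. So a curve of negative square is an embedded sphere of self-intersection $-1$. We call $J$ \emph{generic} if it has this last property.

\begin{theorem}\label{sympl}
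Let $(M,\omega)$ be a symplectic four-manifold, and let $W\subset H^2(M,\IR)$ be a maximal positive subspace.

{\rm i)} If $M$ is minimal, then $\omega$ can be deformed through symplectic forms to one with class in $W$.

{\rm ii)} If $M$ is minimal, then any two deformation equivalent symplectic forms with classes in $W$ are joined by a path of symplectic forms with classes in $W$.

{\rm iii)} In general, $W$ contains the class of a symplectic form if and only if it is not orthogonal to the class of any smoothly embedded sphere of self-intersection $-1$.
\end{theorem}

\begin{proof}
We begin with an observation. Let $J$ be compatible with $\omega$, and let $\kd\subset\ke$ be a closed convex cone with $y^2\ge0$ for all $y\in\kd$. Then
\begin{equation}\label{sep}
\text{there is an }a\in W\text{ with }a\cdot y>0\text{ for all }0\ne y\in\kd.
\end{equation}
Indeed, $W^\perp$ is negative definite. So the compact convex set $\{y\in\kd\mid y\cdot[\omega]=1\}$ is disjoint from $W^\perp$, and the two can be separated by a linear form that vanishes on $W^\perp$. Note that the set of $a$ as in (\ref{sep}) is open in $W$.

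i) Choose $J$ generic. There is no curve of negative square, so $\ke=\kn$ by Proposition \ref{decomp}. By (\ref{sep}) and Lemma \ref{sullivan}, there is a closed form $\alpha$ taming $J$ with $[\alpha]\in W$. The segment from $\omega$ to $\alpha$ consists of taming, hence symplectic, forms.

ii) Let $\omega_t$, $0\le t\le1$, be a path of symplectic forms with $[\omega_0],[\omega_1]\in W$. Choose a path of generic compatible $J_t$. By the proof of i), each $J_t$ is tamed by a closed form $\alpha_t$ with class in $W$. We may take $\alpha_0=\omega_0$ and $\alpha_1=\omega_1$. The form $\alpha_t$ also tames $J_s$ for $s$ near $t$, and taming is a convex condition. A partition of unity on $[0,1]$ thus produces a smooth path from $\omega_0$ to $\omega_1$ of closed forms that tame $J_s$ and have classes in $W$.

iii) For $b^+=1$ this is \cite[Thm.\ 4]{LL}, so assume $b^+>1$. Then the class of a smoothly embedded sphere of self-intersection $-1$ is, up to sign, the class of a symplectic sphere, whatever the symplectic form \cite{Li}. No symplectic class is orthogonal to it. This proves that the condition is necessary.

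For the converse choose $J$ generic. As $M$ is neither rational nor ruled, the curves of negative square are pairwise disjoint (\cite{McDimm}, \cite[Ch.\ 7]{Wendl}). So they are finite in number. Let $E_1,\dots,E_k$ be their classes. Proposition \ref{decomp} gives
$$\ke=\kn+\sum_j\IR_{\ge0}E_j.$$
The reflections $y\mapsto y+2(y\cdot E_j)E_j$ generate a group $G\cong(\IZ/2\IZ)^k$ of isometries. Its elements are induced by orientation preserving diffeomorphisms, namely by complex conjugation on the corresponding summands $\overline{\IC\IP}{}^2$.

If $N\in\kn$, then $N\cdot E_j\ge0$ for all $j$. Hence $\rho N\in\ke$ for all $\rho\in G$. It follows that $\rho N\cdot\rho'N'=\rho'\rho N\cdot N'\ge0$ for all $N,N'\in\kn$ and $\rho,\rho'\in G$. So
$$\kd=\sum_{\rho\in G}\rho\,\kn$$
is a $G$-invariant closed convex subcone of $\ke$ on which the square is non-negative.

Take $a\in W$ as in (\ref{sep}). No $E_j$ is orthogonal to $W$, so after a small perturbation we may assume that $a\cdot E_j\ne0$ for all $j$. Choose $\rho\in G$ with $\rho a\cdot E_j>0$ for all $j$. The class $\rho a$ is still positive on $\kd\setminus\{0\}$, and so it is positive on $\ke\setminus\{0\}$. By Lemma \ref{sullivan} it contains a symplectic form. Pulling back by a diffeomorphism, we find that $a$ does too.
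\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Pi$ correspond to $(W,\lambda,B)$ as in Lemma \ref{twistor}. By Lemma \ref{tosympl}, the manifold $M$ is symplectic.

i) Suppose that $W$ contains the class of a symplectic form $\omega$. Rescale it so that $[\omega]^2=\lambda$, and choose a closed form $b$ in the class $B$. Then $\exp(b+i\omega)$ has its period in $T_\Pi$.

Conversely, if $\exp(b+i\omega)$ has its period in $T_\Pi$, then $[\omega]\in W$. If some structure has $\varphi_0=0$, then $M$ is a complex surface with trivial canonical bundle, and so it is spin and minimal. Thus the assertion follows from Theorem \ref{sympl}, iii).

ii) By Lemma \ref{tosympl} we may start from $\exp(b+i\omega)$. Deform $\omega$ as in Theorem \ref{sympl}, i), rescale it, and move $b$ linearly into the class $B$. This proves the first claim.

For the second, let $\exp(b+i\omega)$ have its period in $T_\Pi$. Then $[b]=B+\beta$, where
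$$\beta,[\omega]\in W,\qquad\beta\cdot[\omega]=0,\qquad[\omega]^2=\lambda+\beta^2.$$
By shrinking $\beta$ to zero and rescaling $\omega$ accordingly, we deform the structure over $T_\Pi$ until $[b]=B$. Do this for both given structures. Their symplectic forms are deformation equivalent. Join them by a path as in Theorem \ref{sympl}, ii), rescaled to have square $\lambda$, and join their $B$-fields linearly. The constant factors are joined by a path in $\IC^*$.

iii) This part uses only homogeneous dynamics. By Lemma \ref{tosympl}, and because being symplectic is an open condition, the periods in the given deformation class include all $\exp(B+i\alpha)e$ with $B\in H$ and $\alpha\in U$. Here $U\subset H$ is a non-empty open cone. Denote this open subset of $\widetilde Q$ by $\widetilde U$.

Let $G={\rm SO}_0(\widetilde H)\cong{\rm SO}_0(4,20)$, and let $\Gamma\subset G$ be the lattice of integral isometries. Define $a_t\in G$ by $e\mapsto t^{-1}e$, $f\mapsto tf$ and the identity on $H$. Then $a_t\exp(x)e=t^{-1}\exp(tx)e$. So $\widetilde U$ is invariant under all $a_t$ and under $N=\exp(H)$.

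Fix $v\in\widetilde Q$. As $G$ is transitive on $\widetilde Q$, the set $\ko=\{h\in G\mid hv\in\widetilde U\}$ is open and non-empty. It is invariant under left multiplication by $a_t$ and $N$. We must show that it meets $\Gamma$.

We use Margulis' thickening argument. Conjugation by $a_t$, $t\ge1$, does not expand the stabilizer of the line $\IR e$. So there are a neighbourhood $Y$ of the identity in this stabilizer and a non-empty open set $\ko'\subset G$ with
$$(a_tya_t^{-1})^{-1}\ko'\subset\ko\qquad\text{for all }y\in Y,\ t\ge1.$$
The set $YN$ is open in $G$, and $a_t$ acts on $G/\Gamma$ in a mixing way \cite{HM}. Hence, for large $t$, there are $y\in Y$, $u\in N$ and $\gamma\in\Gamma$ with $a_tyu\gamma\in\ko'$. Then $a_tu\gamma\in\ko$, and so $\gamma\in\ko$.
\end{proof}

Part iii) is close in spirit to the theorem of Entov and Verbitsky \cite{EV}, who deduced from Ratner's theory that irrational symplectic classes on K3 have dense orbits under diffeomorphisms.

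Finally, we record when surjectivity holds literally. This follows from known classification results.

\begin{corollary}\label{classif}
Let $M$ be an oriented four-manifold that carries a generalized Calabi--Yau structure. Every point of $\widetilde Q$ is a period if and only if $M$ is minimal with $b^+=1$, or $M$ underlies a K3 surface, a complex torus, or a primary Kodaira surface.
\end{corollary}

\begin{proof}
If $b^+=1$, the twistor spaces are the pairs $\{v,\bar v\}$, and the set of periods is invariant under conjugation. So Theorem \ref{thmB}, i) applies.

If $b^+>1$, then $\widetilde Q$ has points with $r=0$. Surjectivity thus forces $M$ to be a complex surface with trivial canonical bundle. By Kodaira's classification \cite[Ch.\ VI]{BHPV} it is one of the three listed types.

For K3 surfaces the period map is surjective by \cite{Huy}, or by Theorem \ref{thmA}. The other two types are nilmanifolds, so every cohomology class has an invariant representative \cite{Nomizu}. For an invariant form, both Mukai pairings are constant multiples of an invariant volume form. The pointwise conditions on $\varphi$ then follow from the cohomological ones.
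\end{proof}

\begin{remark}
Let $\omega$ be a symplectic form on K3 that is deformation equivalent to a K\"ahler form. It is not known whether $\omega$ is K\"ahler; compare \cite[Question 1.4]{AV}. Fix any positive three-space $W$ containing $[\omega]$. By Theorem \ref{sympl}, ii), the form $\omega$ can be joined to a cohomologous hyperk\"ahler form by a path whose classes, after rescaling, stay on a sphere in $W$. So the question concerns only deformations over this two-sphere. The proof of Theorem \ref{sympl} does not extend to families with two or more parameters, since curves of self-intersection $-2$ appear in those.
\end{remark}

\section{The $B$-field as a Lagrangian fibration}\label{Lag}

We return to the setting of Section \ref{HK}. By Theorem \ref{thmA}, i), the period map makes $\gn$ a complex manifold of dimension $b_2(M)$, in general not Hausdorff. Consider on $\widetilde Q$ the closed real $(1,1)$-form
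$$\Omega=i\partial\bar\partial\log\langle v,\bar v\rangle,$$
where $v$ is any local holomorphic lift to $\widetilde H_\IC$. Up to a constant it is the curvature of the tautological line bundle. So for $n=1$ it is the form used in \cite{Huy}.

\begin{proof}[Proof of Theorem \ref{thmA}, {\rm ii)}]
Identify the tangent space of $\widetilde Q$ at $v$ with $\{v,\bar v\}^\perp$. The hermitian form associated with $\Omega$ is then $\langle u,\bar u'\rangle/\langle v,\bar v\rangle$. It is non-degenerate, of signature $(2,b_2-2)$. Hence $\kp^*\Omega$ is a symplectic form on $\gn$.

By part i), the open set $r\ne0$ of $\gn$ is identified via $v=\exp(x)e$ with the tube
$$\{x\in H_\IC\mid q({\rm Im}\,x)>0\}.$$
On it the class of the $B$-field is ${\rm Re}\,x$, and $\langle v,\bar v\rangle=2q({\rm Im}\,x)$. For $B\in H$, the anti-holomorphic involution $x\mapsto2B-\bar x$ preserves this function, so it changes the sign of $\Omega$. Its fixed locus is the fibre $\{{\rm Re}\,x=B\}$. This fibre is therefore isotropic, and it has half the real dimension of $\gn$. By Proposition \ref{structure}, the fibre over $B=0$ consists of the isomorphism classes of the $\exp(i\omega)$ with $\omega$ a hyperk\"ahler form belonging to $\gt$.
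\end{proof}

\end{document}
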